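# Pseudo-holomorphic curves and Stein structures on symplectic fillings of L-spaces

Claude

*Autonomous unpublished manuscript*

**Table of contents.**

0. Introduction. *0.1. Fillings of L-spaces. 0.2. Sketch of the proof. 0.3. The Levi problem. 0.4. The continuity principle.*
1. Pseudoconcave sets. *1.1. The Levi form. 1.2. The obstruction to plurisubharmonic functions.*
2. The continuity principle. *2.1. A two-point inequality. 2.2. Proof of Theorem 4.*
3. Monopoles that avoid a pseudoconcave set. *3.1. Moduli spaces. 3.2. Splitting the moduli spaces. 3.3. Proof of Theorem 3.*
4. Stein structures. *4.1. Proofs of Theorems 1 and 2. 4.2. Examples.*

References.

## 0. Introduction.

### 0.1. Fillings of L-spaces.

Let $(Y,\xi)$ be a closed connected cooriented contact 3-manifold. A compact connected symplectic 4-manifold $(W,\omega)$ with oriented boundary $Y$ is a *weak filling* if $\omega|_\xi>0$. It is *minimal* if it contains no embedded symplectic sphere of square $-1$. By a *deformation* we mean a smooth path $(\omega_t,\xi_t)$ of weak fillings on $W$.

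The filling is a *Liouville domain* if $\omega=d\lambda$, $\xi=\ker\lambda|_Y$, and the field $Z$ defined by $\iota_Z\omega=\lambda$ points outwards along $Y$. It is a *strong filling* if such a $\lambda$ exists near $Y$. A Liouville domain is *Weinstein* if $Z$ is gradient-like for a Morse function having $Y$ as its regular maximal level. Every Weinstein domain is Weinstein homotopic to a Stein domain [CE, Theorem 1.1].

Weak, strong, Liouville and Stein fillability are four different properties of $(Y,\xi)$, by examples of Eliashberg [El-2], Ghiggini [Gh] and Bowden [Bo]. This paper decides whether they can differ on an *L-space*, that is, on a rational homology sphere with $\widehat{HF}(Y)$ free of rank $|H_1(Y,\mathbb Z)|$.

**Theorem 1.** *Let $Y$ be an L-space with an arbitrary contact structure.*

*i) Every minimal weak filling of $Y$ can be deformed to a Stein filling.*

*ii) If two Stein structures on such a filling are joined by a deformation of weak fillings, then they are Weinstein homotopic.*

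Blowing down, one obtains

**Corollary 1.** *A weakly fillable contact structure on an L-space is Stein fillable.*

For Liouville domains a much weaker hypothesis suffices. Let $c(\xi)$ be the class of the empty orbit set in the embedded contact homology $ECH(Y,\xi;\mathbb Z/2)$, and let $U$ be the usual endomorphism of degree $-2$. By [Ta-2] and [KLT], $ECH(Y,\xi)\cong HF^+(-Y)$ as modules over $U$. In particular $U$ is surjective when $Y$ is an L-space.

**Theorem 2.** *Let $(W,\lambda)$ be a four-dimensional Liouville domain with connected boundary $(Y,\xi)$, and suppose that $c(\xi)\in\operatorname{Im}U$.*

*i) $\lambda$ is homotopic, through Liouville structures, to a Weinstein structure.*

*ii) Any two Weinstein structures in this Liouville homotopy class are Weinstein homotopic.*

**Remark.** 1. The first result of this kind is Eliashberg's theorem on fillings of $S^3$ [El-1]. The closest general results known to me assume planarity. Minimal fillings of planar contact manifolds deform to Stein fillings, by Wendl [We-1] and Niederkrüger–Wendl [NW]. Lisi, Van Horn-Morris and Wendl [LVW] extend this, together with uniqueness, to a class of spinal open books with planar pages. These proofs foliate the filling by curves of genus zero. Many contact L-spaces are not planar, see 4.2, and no foliation is used here.

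2. For Seifert manifolds, Lecuona and Lisca [LL] showed that if some contact structure is fillable, then some contact structure is Stein fillable. For general L-spaces, Ozsváth and Szabó [OS-1, Theorem 1.4] showed that every weak filling is negative definite. We shall use their result.

3. For general domains it is not known whether Liouville homotopic Weinstein structures are Weinstein homotopic, see [AEN, §2].

### 0.2. Sketch of the proof.

The plan comes from the paper [IS] of Ivashkovich and Shevchishin on envelopes of meromorphy of symplectic spheres. They move a pseudo-holomorphic curve in a family, through all its degenerations, and a continuity principle keeps the family inside the envelope. Here the envelope is replaced by the complement of a pseudoconcave set.

*Step 1: The obstruction.* Choose a compatible almost complex structure $J$ on $W$ with no compact $J$-curves. A strictly $J$-plurisubharmonic function would give a Weinstein structure. If there is none, then $W$ contains a compact pseudoconcave set $K$.

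*Step 2: Continuity.* A family of $J$-curves of bounded area that starts in the complement of $K$ never reaches $K$.

*Step 3: Construction of the family.* Solutions of the Seiberg–Witten equations on the completion of $W$ concentrate along $J$-curves. By Step 2, the solutions that concentrate away from $K$ form an open and closed part of each moduli space. The hypothesis $c(\xi)\in\operatorname{Im}U$ forces this part to sweep out a point of $K$, which is a contradiction.

Two intermediate results may be useful elsewhere.

### 0.3. The Levi problem.

By Grauert's theorem, a strictly pseudoconvex complex surface without compact curves is Stein. The almost complex analogue fails, as McDuff's Liouville domains with disconnected boundary show [McD]. It holds under our condition on the boundary.

**Theorem 3.** *Let $(W,\omega)$ be a weak filling of $(Y,\xi)$ such that $\omega|_Y$ is exact and $c(\xi)\in\operatorname{Im}U$. Let $J$ be an $\omega$-compatible almost complex structure with $J\xi=\xi$ and with no compact $J$-curve. Then $W$ carries a strictly $J$-plurisubharmonic function $\varphi\le0$ whose zero set is $Y$ and is a regular level.*

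### 0.4. The continuity principle.

All structures are $C^\infty$. A *$J$-curve* in an almost complex 4-manifold $X$ is the image of a proper $J$-holomorphic map from a Riemann surface, possibly open or disconnected, which is an embedding outside a discrete set.

A nonempty compact set $K\subset X$ is *pseudoconcave* if there is no point $p\in K$ and smooth strictly plurisubharmonic function $f$ near $p$ such that $f|_K$ has a local maximum at $p$. For integrable $J$ these are the local maximum sets of Słodkowski [Sl].

**Theorem 4.** *Let $(X,\omega)$ be a symplectic 4-manifold without boundary and $J$ a compatible almost complex structure. Let $K\subset X$ be pseudoconcave and contain no compact $J$-curve. Then for every $a>0$ there is a compact neighbourhood $V$ of $K$ such that every $J$-curve of area at most $a$ that meets $V$ also meets $K$.*

In [IS] the continuity principle is applied where the structure is integrable. Theorem 4 requires no integrability, no regularity of $K$, and no bound on the genus.

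## 1. Pseudoconcave sets.

### 1.1. The Levi form.

For a smooth function $f$ and a tangent vector $v$ put
$$\mathcal L_f(v)=-d(df\circ J)(v,Jv),\qquad |df|_v^2=df(v)^2+df(Jv)^2 .$$
The function $f$ is *strictly plurisubharmonic* if $\mathcal L_f$ is positive definite. For a $J$-holomorphic disk $u(s+it)$ and a function $\chi$ of one variable,
$$\mathcal L_f(u_s)=\Delta(f\circ u),\qquad \mathcal L_{\chi\circ f}(v)=\chi'\mathcal L_f(v)+\chi''|df|_v^2. \tag{1.1.1}$$

Suppose that $df_p\ne0$ and that $\mathcal L_f$ is positive on the complex line $\ell_p=\ker df_p\cap J\ker df_p$. By (1.1.1), $e^{Mf}$ is then strictly plurisubharmonic near $p$ for large $M$. This proves

**Lemma 1.1.1.** *If $K$ is pseudoconcave, $f|_K$ has a local maximum at $p$, and $df_p\neq0$, then $\mathcal L_f\le0$ on $\ell_p$.*

A regular level of $f$ is *$J$-convex* if $\mathcal L_f>0$ on the lines $\ell_p$. Equivalently, these lines form a positive contact structure on the boundary of the sublevel set. Thus the boundary of a weak filling is $J$-convex whenever $J$ is compatible and $J\xi=\xi$. By (1.1.1), a $J$-curve cannot touch a $J$-convex level from below.

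### 1.2. The obstruction to plurisubharmonic functions.

The next argument is known for complex manifolds, see [Si], and does not use integrability.

**Lemma 1.2.1.** *If a compact set $Q\subset X$ has no pseudoconcave subset, then some smooth function on $X$ is strictly plurisubharmonic near $Q$.*

**Proof.** Suppose there is no such function, and let $S$ be the unit sphere bundle of $TX$ over $Q$. The linear subspace $\{\mathcal L_f|_S: f\in C^\infty(X)\}$ of $C^0(S)$ misses the open cone of positive functions. By the Hahn–Banach theorem there is a probability measure $\mu$ on $S$ with $\int\mathcal L_f\,d\mu=0$ for all $f$. Let $K\subset Q$ be the projection of its support. We show that $K$ is pseudoconcave.

Let $f$ be strictly plurisubharmonic near $p\in K$, and let $f|_K$ have a local maximum $f(p)=0$. Subtracting a small multiple of $\operatorname{dist}(p,\cdot)^2$ makes the maximum strict. Choose small balls $B'\Subset B$ about $p$ and $\delta>0$ such that $f<-2\delta$ on $K\cap(\overline B\setminus B')$.

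Take a smooth convex function $\chi$ that vanishes on $(-\infty,-\delta]$ and has $\chi'>0$ elsewhere. Multiply $\chi\circ f$ by a cut-off function supported in $B$ and equal to $1$ near $\overline{B'}$. The product $F$ has $\mathcal L_F\ge0$ over $K$ and $\mathcal L_F>0$ near $p$. Hence $\int\mathcal L_F\,d\mu>0$, a contradiction. q.e.d.

**Lemma 1.2.2.** *A pseudoconcave subset $K$ of a $J$-curve $C$ contains a compact $J$-curve.*

**Proof.** Strictly plurisubharmonic functions exist locally, so $K$ has no isolated points. Hence $K$ meets the smooth part $C^\circ$ of $C$. It suffices to show that $K\cap C^\circ$ is open in $C^\circ$, for then $K$ contains an irreducible component of $C$.

Suppose $p_0\in K\cap C^\circ$ is not an interior point. In a holomorphic coordinate $\zeta$ on $C^\circ$, take $\zeta_0\notin K$ close to $p_0$, and let $p\in K$ be a nearest point to $\zeta_0$. The function $|\zeta-\zeta_0|^{-2}$ is strictly subharmonic near $p$, and its restriction to $K$ has a local maximum there.

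Extend it smoothly to a neighbourhood of $p$ in $X$. The Levi form of the extension is positive on $T_pC$. The Levi form of $\operatorname{dist}(\cdot,C)^2$ at $p$ is nonnegative, with kernel $T_pC$. Adding a large multiple of this function gives a strictly plurisubharmonic function near $p$ with the same values on $K$. This contradicts pseudoconcavity. q.e.d.

## 2. The continuity principle.

### 2.1. A two-point inequality.

Fix a $J$-invariant metric on $X$. The following lemma replaces Oka's theorem on the plurisubharmonicity of $-\log\operatorname{dist}$. Its constant does not depend on the curvature of the disk. Doubling the variables is a device from the theory of viscosity solutions [CIL]. For related estimates in smoothly bounded almost complex domains, see [DS].

**Lemma 2.1.1.** *Let $K\subset X$ be pseudoconcave. There is a constant $A$ such that for every $\psi\in C^\infty(X)$ there is $\varepsilon_0>0$ with the following property. Let $u:\mathbb D\to X$ be an immersed $J$-holomorphic disk, and suppose that the function*
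$$(x',\zeta)\mapsto\psi(x')-\log\operatorname{dist}(x',u(\zeta))$$
*on $K\times\mathbb D$ has a local maximum at $(x,0)$, where $0<\operatorname{dist}(x,u(0))<\varepsilon_0$. Then some unit vector $b\in T_xX$ satisfies*
$$\mathcal L_\psi(b)\le A\,(1+|d\psi|_b). \tag{2.1.1}$$

**Proof.** Put $y=u(0)$. Cover $K$ by finitely many charts. In one of them, make a uniformly bounded linear change of coordinates so that $J(y)=i$ and the metric at $y$ is Euclidean.

Write $x-y=\varepsilon e$ with $|e|=1$. Rescale the parameter so that $a=u_s(0)$ has length one. The constants in $O(\cdot)$ depend only on $J$ and the metric near $K$. Terms $o(1)$ tend to zero with $\varepsilon$, at a rate that may also depend on $\psi$.

By Taylor's formula,
$$\operatorname{dist}(x',y')^2=G(x',y')[x'-y',x'-y']$$
near the diagonal, where $G$ is a smooth family of symmetric bilinear forms and $G(y,y)$ is the metric. Thus $h=\log\operatorname{dist}$ satisfies, at $(x,y)$,
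$$d_xh=\varepsilon^{-1}\langle e,\cdot\rangle+O(1),\qquad d_yh=-\varepsilon^{-1}\langle e,\cdot\rangle+O(1). \tag{2.1.2}$$
Maximality in $\zeta$ gives $d_yh(a)=d_yh(ia)=0$. Hence
$$\langle e,a\rangle=O(\varepsilon),\qquad \langle e,ia\rangle=O(\varepsilon). \tag{2.1.3}$$

*Step 1. Choice of a direction at $x$.* Let $\tau=d\psi_x-d_xh$, which is nonzero for small $\varepsilon$. We seek $b=a+\varepsilon\kappa e$, with $\kappa\in\mathbb C$, such that $\tau(b)=\tau(J(x)b)=0$.

The map $\kappa\mapsto(\tau(b),\tau(J(x)b))$ is real affine. Since $J(x)=i+O(\varepsilon)$, its linear part is
$$\kappa\mapsto(-\operatorname{Re}\kappa,\operatorname{Im}\kappa)+o(1)|\kappa|.$$
By (2.1.2) and (2.1.3), its constant term is $O(1+|d\psi|_a)$, where $a$ is viewed as a vector at $x$. So a solution exists, and
$$|\kappa|=O(1+|d\psi|_a). \tag{2.1.4}$$
In particular $\varepsilon|\kappa|$, $\varepsilon|\kappa|^2$ and $b-a$ are all $o(1)$.

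*Step 2. A test function.* By the Nijenhuis–Woolf theorem there is a small embedded $J$-holomorphic disk $v$ with $v(0)=x$ and $v_s(0)=b$. Let $\pi$ be a smooth map from a neighbourhood of $x$ to $\mathbb C$ with $\pi\circ v=\mathrm{id}$. Put
$$f(x')=\psi(x')-h\bigl(x',u(\pi(x'))\bigr).$$
Then $f|_K$ has a local maximum at $x$. Moreover $df_x=\tau$, because $d_yh$ vanishes on the tangent plane of $u$. Lemma 1.1.1 gives $\mathcal L_f(b)\le0$. By (1.1.1), this reads
$$\mathcal L_\psi(b)\le\Delta\bigl[h(v(\zeta),u(\zeta))\bigr]_{\zeta=0}. \tag{2.1.5}$$

*Step 3. Estimate of the Laplacian.* Differentiating the equation $u_t=J(u)u_s$ gives
$$\Delta u=dJ(u_t)u_s-dJ(u_s)u_t.$$
So $\Delta u$ is a fixed smooth function of $(u,u_s)$, and the same holds for $v$. Consequently $w=v-u$ satisfies, at $\zeta=0$,
$$w=\varepsilon e,\qquad w_s=\varepsilon\kappa e,\qquad w_t=\varepsilon i\kappa e+O(\varepsilon),\qquad \Delta w=O\bigl(\varepsilon(1+|\kappa|)\bigr).$$
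The form $H=G(v,u)$ is Euclidean up to $O(\varepsilon)$ at $\zeta=0$, and $H_s,H_t,\Delta H$ are $O(1)$ there. Therefore $q=\varepsilon^{-2}H[w,w]$ satisfies, at $\zeta=0$,
$$q=1+O(\varepsilon),\qquad q_s=2\operatorname{Re}\kappa+O(1),\qquad q_t=-2\operatorname{Im}\kappa+O(1),$$
$$\Delta q=4|\kappa|^2+O(1+|\kappa|).$$
The terms quadratic in $\kappa$ cancel:
$$2\Delta[h(v,u)]=\frac{\Delta q}{q}-\frac{q_s^2+q_t^2}{q^2}=O(1+|\kappa|).$$
Combine this with (2.1.4) and (2.1.5). Since $b=a+o(1)$, normalizing $b$ gives (2.1.1). q.e.d.

### 2.2. Proof of Theorem 4.

We quote two facts.

a) A sequence of $J$-curves of bounded area has a subsequence converging, locally in the Hausdorff sense, to a possibly empty $J$-curve. This is Gromov compactness without a genus bound, see [Ta-1, §3].

b) A smooth $J$-holomorphic map of the closed disk can be uniformly approximated by $J$-holomorphic immersions [ST]. Compare the perturbation of cusps in [IS, §3.3].

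Suppose the theorem is false. Then there are $J$-curves $C_n$ of area at most $a$, disjoint from $K$, with $\operatorname{dist}(C_n,K)\to0$. By a) we may assume $C_n\to C$. The set $Q=K\cap C$ is compact and nonempty.

By Lemma 1.2.2, $Q$ has no pseudoconcave subset. By Lemma 1.2.1 there are a relatively compact open set $O\supset Q$, a function $\psi_0$ and a number $c>0$ such that, on $\overline O$, we have $\psi_0\ge0$ and $\mathcal L_{\psi_0}(b)\ge c$ for all unit vectors $b$.

Put $\psi=e^{M\psi_0}$. For large $M$, every unit vector $b$ over $\overline O$ satisfies
$$\mathcal L_\psi(b)-A|d\psi|_b\ \ge\ Me^{M\psi_0}\bigl(c+M|d\psi_0|_b^2-A|d\psi_0|_b\bigr)\ \ge\ \frac{Mc}2\ >\ A. \tag{2.2.1}$$
Fix such an $M$.

Maximize $\Phi(x,y)=\psi(x)-\log\operatorname{dist}(x,y)$ over $(K\cap\overline O)\times C_n$, and let $(x_n,y_n)$ be a maximum point. Points of $Q$ are limits of points of $C_n$, so the maxima tend to $+\infty$ and $\operatorname{dist}(x_n,y_n)\to0$. Every accumulation point of $x_n$ then lies in $Q$. Hence $x_n\in O$ for large $n$.

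If $y_n$ is a smooth point of $C_n$, Lemma 2.1.1 contradicts (2.2.1).

Otherwise, parametrize a branch of $C_n$ at $y_n$ by a map $u:\overline{\mathbb D}\to C_n$ whose boundary circle consists of smooth points. If the maximum is also attained on that circle, we are in the previous case. If not, use b) to replace $u$ by an immersed disk $u'$ that is disjoint from $K$ and within $1/n$ of $u$. For $u'$ close enough to $u$, the maximum of $\Phi(x,u'(\zeta))$ over $(K\cap\overline O)\times\overline{\mathbb D}$ is at least $\Phi(x_n,y_n)-1$ and is attained at an interior $\zeta$. As before, the maximizing $x$ lies in $O$ for large $n$. Lemma 2.1.1 again contradicts (2.2.1). q.e.d.

## 3. Monopoles that avoid a pseudoconcave set.

### 3.1. Moduli spaces.

This subsection states the gauge theory that we quote. We use the Seiberg–Witten equations with Taubes's large parameter $r$, as set up in [Ta-2] and [HT, §§2, 4].

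Only the canonical $\mathrm{Spin}^c$ structure occurs. Its positive spinor bundle is $E\oplus(\Lambda^{0,2}\otimes E)$, with $E$ the trivial line bundle. A solution consists of a connection on $E$ and a spinor $(\alpha,\beta)$, taken modulo gauge. The auxiliary perturbations needed for transversality are generic and sufficiently small, depending on $r$. All counts are modulo 2.

**Theorem 3.1.1** ([Ta-2], [HT, §§2–3]). *Suppose that $c(\xi)\in\operatorname{Im}U$. There are a contact form $\theta$ for $\xi$, a cylindrical almost complex structure $J_Y$ on $\mathbb R\times Y$, and $L>0$ such that the following holds for all large $r$.*

*The solutions on $Y$ of energy less than $2\pi L$ form a finite set $\mathcal G$ of irreducible nondegenerate solutions. One of them, $\mathfrak a_\varnothing$, corresponds to the empty orbit set. A solution on $\mathbb R\times Y$ whose limit at $+\infty$ lies in $\mathcal G$ has its limit at $-\infty$ in $\mathcal G$.*

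*On the $\mathbb Z/2$-vector space with basis $\mathcal G$, let $\partial$ count index one solutions on $\mathbb R\times Y$ modulo translation. Let $U$ count index two solutions with $\alpha(0,p)=0$, for a generic $p\in Y$. Then there are chains $\sigma,\sigma'$ with*
$$\partial\sigma=0,\qquad U\sigma=\mathfrak a_\varnothing+\partial\sigma'. \tag{3.1.1}$$

To obtain this form of the statement, write (3.1.1) in the ECH complex of a nondegenerate contact form and take $L$ above all actions involved. Then pass to an $L$-flat approximation and apply Taubes's isomorphism. Part V of [Ta-2] identifies the two $U$-maps.

Now let $(W,\omega,J)$ be as in Theorem 3. We attach an end by the construction of [OO] and [El-3]. Write $\omega|_Y=d\eta$. In a suitable collar, with $Y=\{t=0\}$, we have $\omega=d(\eta+t\theta)$. Extend $\omega$ to $\widehat W=W\cup([0,\infty)\times Y)$ by
$$\omega=d(\chi(t)\eta+t\theta),$$
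where $\chi=1$ near $0$ and $\chi$ decreases slowly to $0$. Then
$$\omega^2=2\,dt\wedge(\theta+\chi'\eta)\wedge(\chi\,d\eta+t\,d\theta)>0,$$
and $\omega|_\xi>0$ on every level. After scaling $\omega$ by a constant and substituting $t=t_0e^s$ with $t_0$ large, we have $\omega=d(e^s\theta)$ for $s\ge0$.

Extend $J$ to a compatible structure that equals $J_Y$ for $s\ge0$. We do this so that the complex tangencies of each level $t\ge0$ are equal to $\xi$, or $C^1$-close to $\xi$ when $t$ is near $0$. All these levels are $J$-convex. By the maximum principle, $\widehat W$ contains no compact $J$-curve. Put $X=\widehat W\setminus\{s\ge1\}$.

For $\mathfrak a\in\mathcal G$, let $\mathcal M_k(\mathfrak a)$ be the space of index $k$ solutions on $\widehat W$ asymptotic to $\mathfrak a$.

**Theorem 3.1.2** ([HT, §§4–7], based on [KM, §§24–26] and [Ta-2, IV]). *For large $r$ and $k\le2$ the following holds.*

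*i) $\mathcal M_k(\mathfrak a)$ is a $k$-manifold, empty for $k<0$. It is compactified by broken solutions, and the usual gluing theorem holds. A broken solution consists of a solution on $\widehat W$ and solutions of positive index on $\mathbb R\times Y$. Their limits lie in $\mathcal G$ and their indices add up to $k$. Convergence to a broken solution includes convergence, on compact subsets of $\widehat W$, to its first component.*

*ii) There is a constant $a$, independent of $r$, with this property. For any sequence of such solutions with $r_n\to\infty$, there are a subsequence and a possibly empty $J$-curve $C\subset X$ of area at most $a$ such that $|\alpha_n|\to1$ uniformly on compact subsets of $X\setminus C$, and every point of $C$ is a limit of points $x_n$ with $|\alpha_n(x_n)|\to0$.*

*iii) $\mathcal M_0(\mathfrak a_\varnothing)$ consists of a single solution, and for it $|\alpha|\to1$ on compact sets as $r\to\infty$.*

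Parts ii) and iii) are the analytic statements behind the holomorphic curves axiom of [HT, Theorem 1.9]. Part iii) is the case in which the only curve with the given asymptotics is the empty curve.

**Remark.** In [HT] the form $\omega$ is assumed exact, which covers Theorem 2. Exactness serves there to exclude closed curves, and to bound the energy of a solution by converting $\int F\wedge\omega$ into a boundary integral, where $F$ is the curvature of $E$.

Both uses remain valid in our setting. Closed curves have been excluded above. For the energy, let $\lambda$ be any 1-form on $\widehat W$ equal to $e^s\theta$ near $\{s\ge0\}$. Then $\omega-d\lambda$ is closed and compactly supported, and $F$ is exact because $E$ is trivial. Hence
$$\int F\wedge(\omega-d\lambda)=0,$$
so Stokes' formula gives the same boundary integral as in the exact case. A similar observation is made in [Hu, §2]. The same analysis is applied to non-exact cobordisms in [Ge].

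### 3.2. Splitting the moduli spaces.

Suppose that $K\subset W$ is pseudoconcave. Let $V\subset X$ be the neighbourhood of $K$ given by Theorem 4 for the constant $a$ of Theorem 3.1.2. For a solution $\mathfrak d$ on $\widehat W$, put
$$m(\mathfrak d)=\min_V|\alpha|.$$

**Lemma 3.2.1.** *For large $r$, no solution $\mathfrak d\in\mathcal M_k(\mathfrak a)$ with $k\le2$ and $\mathfrak a\in\mathcal G$ has $m(\mathfrak d)=\frac12$.*

**Proof.** Otherwise take such solutions $\mathfrak d_n$ with $r_n\to\infty$, and let $C$ be a limit curve as in Theorem 3.1.2 ii). Since $m(\mathfrak d_n)$ does not tend to $1$, the curve $C$ meets $V$. By Theorem 4 it meets $K$, which lies in the interior of $V$. Hence $m(\mathfrak d_n)\to0$, a contradiction. q.e.d.

Fix a large $r$ and define
$$\mathcal M_k'(\mathfrak a)=\{\mathfrak d\in\mathcal M_k(\mathfrak a): m(\mathfrak d)>\tfrac12\}.$$
The function $m$ extends continuously to broken solutions, where it depends only on the component on $\widehat W$. So Lemma 3.2.1 gives

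**Corollary 3.2.2.** *The set $\mathcal M'_k(\mathfrak a)$ is open and closed in $\mathcal M_k(\mathfrak a)$. A solution sufficiently close to a broken solution lies in $\mathcal M'$ if and only if the $\widehat W$-component of that broken solution does.*

### 3.3. Proof of Theorem 3.

**Proposition 3.3.1.** *$W$ contains no pseudoconcave set.*

The proof moves a point constraint to a place that the curves cannot reach. McDuff [McD] used this idea to rule out additional boundary components, and [We-2] relates it to the $U$-map. Here $K$ plays the role of the additional boundary.

**Proof.** Suppose that $K$ exists, and keep the notation of 3.2. Define a linear functional on chains by
$$\epsilon(\mathfrak a)=\#\mathcal M'_0(\mathfrak a).$$
By Theorem 3.1.2 iii),
$$\epsilon(\mathfrak a_\varnothing)=1. \tag{3.3.1}$$
By Corollary 3.2.2, the ends of the 1-manifold $\mathcal M_1'(\mathfrak a)$ correspond to pairs formed by an index one solution on $\mathbb R\times Y$ from $\mathfrak a$ to some $\mathfrak b$ and a point of $\mathcal M'_0(\mathfrak b)$. Hence
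$$\epsilon\circ\partial=0. \tag{3.3.2}$$

Choose a generic path $\gamma:[0,\infty)\to\widehat W$ that starts in the interior of $V$ and satisfies $\gamma(s)=(s,p)$ for large $s$. Put
$$\mathcal N_k(\mathfrak a)=\{(\mathfrak d,s)\in\mathcal M'_k(\mathfrak a)\times[0,\infty):\ \alpha_{\mathfrak d}(\gamma(s))=0\}.$$
These are open and closed parts of the spaces used in the standard proof that cobordism maps commute with $U$. Their dimension is $k-1$. If the evaluation of $\alpha$ must be perturbed for transversality, we keep the perturbation smaller than $\frac14$. Let $h(\mathfrak a)=\#\mathcal N_1(\mathfrak a)$.

We list the boundary points and ends of the 1-manifold $\mathcal N_2(\mathfrak a)$.

a) There are no points with $s=0$, since $|\alpha(\gamma(0))|>\frac12$ on $\mathcal M'_2(\mathfrak a)$.

b) Suppose $s$ stays bounded and the solution breaks. The constraint then lies on the $\widehat W$-component, which must have index at least one. So there are exactly two components, each of index one. By Corollary 3.2.2 these ends contribute $h(\partial\mathfrak a)$.

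c) Suppose $s\to\infty$. The constraint cannot pass to an element of $\mathcal G$, since these have $\alpha(p)\ne0$. It therefore lies on a cylindrical component, which must have index two. The $\widehat W$-component has index zero. By Corollary 3.2.2 these ends contribute $\epsilon(U\mathfrak a)$.

The total number is even, so
$$\epsilon\circ U=h\circ\partial. \tag{3.3.3}$$
Apply $\epsilon$ to (3.1.1) and use (3.3.1)–(3.3.3):
$$1=\epsilon(\mathfrak a_\varnothing)=\epsilon(U\sigma)+\epsilon(\partial\sigma')=h(\partial\sigma)=0.$$
This contradiction proves the proposition. q.e.d.

By Lemma 1.2.1 there is now a strictly plurisubharmonic function $\psi$ near $W$. It remains to adjust it at the boundary.

Since $Y$ is $J$-convex, there is a defining function $\rho\le0$ for $W$ that is strictly plurisubharmonic on a collar $\{\rho\ge-4\delta\}$. Choose a smooth convex function $\chi$ that is constant on $(-\infty,-3\delta]$, has $\chi'>0$ elsewhere, and vanishes at $0$. Choose a cut-off function $\vartheta$ equal to $1$ near $\{\rho\le-2\delta\}$ and to $0$ on $\{\rho\ge-\delta\}$. Put
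$$\varphi=\chi(\rho)+\varepsilon\vartheta\psi .$$

On $\{\rho\le-2\delta\}$ we have $\mathcal L_\varphi\ge\varepsilon\mathcal L_\psi>0$. On the compact set $\{\rho\ge-2\delta\}$ the form $\mathcal L_{\chi(\rho)}$ is positive definite, so $\mathcal L_\varphi>0$ there for small $\varepsilon$. Finally, $\varphi=\chi(\rho)$ near $Y$, and $\varphi$ has no interior maximum. Theorem 3 is proved. q.e.d.

## 4. Stein structures.

### 4.1. Proofs of Theorems 1 and 2.

The passage from plurisubharmonic functions to Weinstein structures goes back to Eliashberg and Gromov, see [CE] and [LVW].

**Lemma 4.1.1.** *Let $(W,\omega)$, $J$ and $\varphi$ be as in Theorem 3, and put $\lambda_\varphi=-d\varphi\circ J$.*

*i) $\lambda_\varphi$ is a Liouville form whose Liouville field is gradient-like for $\varphi$.*

*ii) The forms $(1-t)\omega+t\,d\lambda_\varphi$, $0\le t\le1$, are weak fillings of $(Y,\xi)$.*

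*iii) If $(W,\lambda)$ is a Liouville domain with $d\lambda=\omega$ and $\ker\lambda|_Y=\xi$, then $(1-t)\lambda+t\lambda_\varphi$ is a homotopy of Liouville domains.*

**Proof.** The form $d\lambda_\varphi$ tames $J$, hence so does every form in ii). These forms are therefore symplectic and positive on $\xi=J\xi$.

The Liouville field $Z$ of $\lambda_\varphi$ satisfies
$$d\varphi(Z)=\lambda_\varphi(JZ)=d\lambda_\varphi(Z,JZ)\ge c\,(|Z|^2+|d\varphi|^2)$$
for some $c>0$, because $|Z|$ and $|d\varphi|$ are comparable. In particular $Z$ points outwards along $Y$. This proves i).

In case iii), both $\lambda|_Y$ and $\lambda_\varphi|_Y$ have kernel $\xi$, and both differentials are positive on $\xi$. So these two forms differ by a positive factor. Their convex combinations are positive contact forms, which means that the Liouville fields point outwards. q.e.d.

**Lemma 4.1.2.** *Let $(\omega_t,\xi_t,J_t)$, $t\in[0,1]$, be a smooth family satisfying the hypotheses of Theorem 3. Suppose that $(J_0,\varphi_0)$ and $(J_1,\varphi_1)$ are Stein structures on $W$. Then their Weinstein structures are homotopic.*

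**Proof.** Normalize $\varphi_0$ and $\varphi_1$ to vanish on $Y$. For each $t$, the functions with the properties in Theorem 3 form a nonempty convex set. A function that has these properties for one value of $t$ has them for nearby values.

A partition of unity in $t$ therefore gives a smooth family $\varphi_t$ with the prescribed ends. After a small perturbation in the interior, it has only Morse and birth-death critical points. By Lemma 4.1.1 i), $(-d\varphi_t\circ J_t,\varphi_t)$ is a Weinstein homotopy. q.e.d.

**Proof of Theorem 2.** Take any compatible $J$ with $J\xi=\xi$. Since $\omega$ is exact, there are no compact $J$-curves. Theorem 3 gives a function $\varphi$, which we perturb in the interior to be Morse. Lemma 4.1.1 proves i).

For ii), by [CE, Theorem 1.1] we may assume that the two Weinstein structures come from Stein structures $J_0$ and $J_1$. Let $\lambda_t$ be a Liouville homotopy between them. Join $J_0$ to $J_1$ by structures $J_t$ that are compatible with $d\lambda_t$ and preserve $\ker\lambda_t|_Y$. This is possible because the space of choices is contractible for each $t$. By Gray's theorem the hypothesis on $c(\xi)$ holds for all $t$. Apply Lemma 4.1.2. q.e.d.

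**Proof of Theorem 1.** Since $Y$ is an L-space, $\omega|_Y$ is exact and $c(\xi)\in\operatorname{Im}U$. Choose a compatible $J$ with $J\xi=\xi$ that is generic in the interior of $W$. We show that there is no compact $J$-curve.

Let $C$ be an irreducible one, of geometric genus $g$. It lies in the interior, because $Y$ is $J$-convex. By genericity its index $2(c_1[C]+g-1)$ is nonnegative. The genus formula [IS, Theorem 3] gives
$$[C]^2=c_1[C]+2g-2+2(\delta+\varkappa)\ \ge\ g-1+2(\delta+\varkappa), \tag{4.1.1}$$
where the integers $\delta,\varkappa\ge0$ count self-intersections and cusps, and both vanish only when $C$ is embedded.

The class $[C]$ has positive area, and $W$ is negative definite by [OS-1, Theorem 1.4]. Hence $[C]^2<0$. By (4.1.1), $C$ is an embedded sphere of square $-1$, contrary to minimality.

Now Theorem 3 and Lemma 4.1.1 deform $(W,\omega)$ to a Weinstein domain, and [CE, Theorem 1.1] deforms that to a Stein domain. This proves i).

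For ii), join the two complex structures by a generic path $J_t$ that is compatible with the given deformation $\omega_t$ and preserves $\xi_t$. The ends have no compact curves. An irreducible compact $J_t$-curve has index at least $-1$, hence at least $0$, since the index is even. By the argument above it is an embedded sphere of square $-1$. A Stein surface contains no such smooth sphere [LM]. So Lemma 4.1.2 applies. q.e.d.

### 4.2. Examples.

**Example 1.** The link of a rational surface singularity is an L-space [Ne]. Its canonical contact structure is planar only when the fundamental cycle is reduced [GGP]. Theorem 1 needs neither that condition nor the canonical contact structure.

**Corollary 4.2.1.** *Let $Y$ be the link of a rational surface singularity, with either orientation and any contact structure. Every minimal weak filling $W$ of $Y$ deforms to a Stein filling. In particular $W$ has a handle decomposition with handles of index at most two, and $\pi_1(Y)\to\pi_1(W)$ is surjective.*

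**Example 2.** The double branched cover of a non-split alternating link, or of any quasi-alternating link, is an L-space [OS-2]. The conclusions of Corollary 4.2.1 hold for all these manifolds, many of which are hyperbolic.

**Example 3.** The hypotheses on $Y$ cannot be dropped. Ghiggini's strongly fillable contact structures without Stein fillings [Gh] live on integral homology spheres. So "L-space" cannot be replaced by "rational homology sphere" in Theorem 1. Bowden's examples [Bo] have Liouville fillings and no Stein fillings. By Theorem 2, their contact classes do not lie in the image of $U$.
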